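\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hecke}{Hecke}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\IC}{IC}
\newcommand{\cInd}{\textrm{c-Ind}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
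\newcommand{\fU}{\mathfrak{U}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\pD}{{}^{p}\mathcal{D}}
\newcommand{\hD}{{}^{h}\mathcal{D}}
\newcommand{\pH}{{}^{p}H}
\newcommand{\hH}{{}^{h}H}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ola}{\overleftarrow}
\newcommand{\ora}{\overrightarrow}

\begin{document}

\title{Hecke operators on $\Bun_G$ are t-exact\\ modulo anti-tempered sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a t-structure on the category of $\ol{\mathbb F}_\ell$-sheaves on the stack of $G$-bundles on the Fargues--Fontaine curve for which all Hecke operators are t-exact and all compact objects are bounded. We show that its heart is a Serre quotient of the category of perverse sheaves. There is no condition on the reductive group $G$, on the prime $\ell\neq p$, or on Langlands parameters. As an application, an irreducible representation either never occurs above the expected degree in the cohomology of local shtuka spaces, or occurs arbitrarily far above it. For a cuspidal representation of a semisimple group in banal characteristic, the first case holds exactly when its Hecke transforms vanish on the non-semi-stable locus.
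\end{abstract}

\section*{Introduction}
Let $E$ be a finite extension of $\mathbb Q_p$, and $G$ a connected reductive group over $E$. Fargues' conjecture \cite{Fa} attaches to a discrete Langlands parameter a perverse sheaf on $\Bun_G$ which is an eigensheaf for the Hecke operators $T_V$, $V\in\Rep(\wh G)$. For a cuspidal parameter this contains two vanishing statements. The Hecke transforms must vanish on the non-semi-stable locus, and on the semi-stable locus they must lie in one degree. Gaisin and Imai \cite{GI} proved the first under a Hodge--Newton reducibility condition, and obtained the eigensheaf property for $\mathrm{GL}_2$ and its standard representation.

For general sheaves both statements fail. For example, $T_V$ sends the constant sheaf to a complex whose stalks are the intersection cohomology of a Schubert variety. So $T_V$ is not perverse t-exact. On the other hand, in the categorical conjecture of Fargues and Scholze \cite{FS}, $T_V$ corresponds to the tensor product with a vector bundle on the stack of Langlands parameters. This is t-exact for the standard t-structure, in which coherent complexes are bounded. One therefore expects a second t-structure on $\Bun_G$, and wants to know how it is related to the perverse one. The comparison of t-structures is left open in \cite[I.10]{FS}; see also \cite{HaBei}. In this paper we construct the second t-structure and determine its relation to the perverse one.

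Let $\Lambda=\ol{\mathbb F}_\ell$ with $\ell\ne p$, and put $\cD=D_{\textrm{\'et}}(\Bun_G,\Lambda)$. The \emph{Hecke t-structure} is defined by
\[
 \hD^{\geq0}=\{\sF\in\cD\mid T_V\sF\in\pD^{\geq0}\ \text{for all } V\in\Rep(\wh G)\}.
\]
All $T_V$ are t-exact for it by construction, but it is not clear a priori that $\hD^{\ge0}$ is non-zero. We write $\hH^n$ for its cohomology functors. We call $\sF$ \emph{anti-tempered} if $\hH^n(\sF)=0$ for all $n$. Our main result is the following.

\begin{thmn}
\begin{enumerate}
\item Compact objects of $\cD$ are bounded for the Hecke t-structure. They embed fully faithfully in the quotient of $\cD$ by the anti-tempered objects.
\item We have $\hH^n\simeq\hH^0\circ\pH^n$. The heart of the Hecke t-structure is the quotient of the category of perverse sheaves by the Serre subcategory of anti-tempered ones.
\item If $\sF$ is perverse, then $\pH^n(T_V\sF)$ is anti-tempered for all $n\neq0$.
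\item If $\sF\in\pD^{\geq0}$ is compact, then $T_V\sF\in\pD^{\geq0}$.
\end{enumerate}
\end{thmn}

See Theorem \ref{thm:main}. The stalks of Hecke operators are the cohomology groups of the moduli spaces $\cM^{\leq\mu}_{b,b'}$ of local shtukas. So the theorem has consequences for all of these spaces at once. The expected degree below is specified in Section \ref{sec:app}; it is the middle degree if $b'$ is basic.

\begin{thmn}
Let $b$ be basic, and $\pi$ an irreducible smooth representation of $J_b(E)$. As $b'$ and $\mu$ vary, either $\pi$ never occurs above the expected degree in the compactly supported cohomology of $\cM^{\leq\mu}_{b,b'}$, or it occurs arbitrarily far above it.
\end{thmn}

See Theorem \ref{thm:dich}. We also find that the two vanishing statements in Fargues' conjecture are equivalent, without any knowledge of the parameter.

\begin{thmn}
Assume that $G$ is semisimple and $\ell$ is banal. Let $\pi$ be a cuspidal irreducible representation of $J_b(E)$ with $b$ basic, viewed as a sheaf on $\Bun_G$. Then all $T_V\pi$ vanish on the non-semi-stable locus if and only if $\Hom(\pi,T_V\pi[n])=0$ for all $V$ and all $n\neq0$.
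\end{thmn}

See Theorem \ref{thm:cusp}. We do not treat coefficients of characteristic zero, since we use finiteness theorems for torsion sheaves. We neither use nor prove the categorical conjecture.

The earlier exactness results known to us restrict the parameter, and they rely on global methods or on known cases of the local Langlands correspondence. For cuspidal parameters see Ansch\"utz--Le Bras \cite{ALB} and Hansen \cite{HaSc}. For generic parameters see Hamann--Lee \cite{HL} and Yang--Zhu \cite{YZ}, and the related recent papers \cite{Ca}, \cite{GHILZ}. For $D$-modules on the stack of bundles on a projective curve, the exactness of Hecke operators on the tempered category is a theorem of F\ae rgeman and Raskin \cite{FR}. It is the model for (2) and (3), and Beraldo's work \cite{Be} is the model for (1).

The proofs in \cite{FR} and \cite{Be} rest on Artin vanishing for affine maps. On affinoids, Artin vanishing is known for Zariski-constructible sheaves in characteristic zero (\cite{HaVan}, \cite{BM}). It is false for general sheaves, and sheaves coming from $\Bun_G$ are far from Zariski-constructible. Our first new ingredient is an Artin vanishing theorem for universally locally acyclic sheaves. The second is a statement on the local Hecke stack, which lets us apply it without Whittaker models on $\Bun_G$. Its proof adapts the parity argument of \cite{BGMRR} and the use of the big tilting sheaf in \cite{AR}.

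In Section \ref{sec:Bun}, we fix notation and recall results of \cite{FS}. In Section \ref{sec:Artin}, we prove the vanishing theorem. In Section \ref{sec:charts}, we deduce two estimates for Hecke operators. In Section \ref{sec:local}, we prove the statement on the local Hecke stack. In Section \ref{sec:main}, we prove the main theorem, and in Section \ref{sec:app} we give the applications.

\section{Sheaves on the stack of $G$-bundles}\label{sec:Bun}
Fix a complete algebraically closed extension $C$ of $E$ with value group $\mathbb R_{>0}$ and uncountable residue field $k$. It gives a point $x$ of the Fargues--Fontaine curve attached to $C^\flat$. All spaces are taken over $\Spd C=\Spa C^\flat$, and we omit Tate twists. Base change of $\Bun_G$ to $\Spd C$ does not change $\cD$ by \cite[Corollary V.2.3]{FS}. Smooth means $\ell$-cohomologically smooth. ULA means universally locally acyclic, over $\Spd C$ unless another base is named. We write $\bD$ for Verdier duality.

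For $b\in B(G)$, let $i_b\colon\Bun_G^b\to\Bun_G$ be the stratum of the bundle $\sE_b$, and let $\wt J_b$ be the automorphism group of $\sE_b$. Put $d_b=\langle2\rho,\nu_b\rangle$. Sheaves on $\Bun_G^b$ are complexes of smooth representations of $J_b(E)$. The objects
\[
 P_{b,K}=i_{b!}\,\cInd_K^{J_b(E)}\Lambda\,[-d_b],
\]
for open pro-$p$ subgroups $K$, are compact generators of $\cD$. An object is compact if and only if its stalks are compact and almost all zero \cite[Theorem V.4.1]{FS}. It is ULA if and only if the $K$-invariants of its stalks are perfect for all $K$ \cite[Theorem V.7.1]{FS}. Irreducible smooth representations are admissible \cite[II.2.8]{Vi}.

The perverse t-structure is generated by the $P_{b,K}$. Thus $\sF\in\pD^{\le0}$ if $i_b^*\sF$ lies in degrees $\le d_b$ for all $b$, and $\sF\in\pD^{\ge0}$ if $i_b^!\sF$ lies in degrees $\ge d_b$ for all $b$.

\begin{lem}\label{lem:dual}
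For any $\sF\in\cD$, we have $\sF\in\pD^{\le0}$ if and only if $\bD\sF\in\pD^{\ge0}$, and $\sF\in\pD^{\ge0}$ if and only if $\bD\sF\in\pD^{\le0}$.
\end{lem}
\begin{proof}
The stratum $\Bun_G^b$ is smooth of dimension $-d_b$, so the first claim follows from $i_b^!\bD=\bD i_b^*$. By \cite[Theorem V.5.1]{FS} and its proof, Bernstein--Zelevinsky duality exchanges $P_{b,K}$ with the object corepresenting $\sF\mapsto(i_b^*\sF)^K[d_b]$. Hence $(i_b^*\bD\sF)^K[d_b]$ is the linear dual of $(i_b^!\sF)^K[d_b]$. This gives the second claim.
\end{proof}

Let $\cH$ be the category of ULA complexes with bounded support on the local Hecke stack at $x$. It has a convolution $\star$, a duality $\bD$, an involution $\sw^*$ reversing modifications, and a perverse t-structure. The heart is $\Rep(\wh G)$ through $V\mapsto S_V$ \cite[Chapter VI]{FS}. For $S\in\cH$ put
\[
 T_S\sF=\ora h_*(\ola h^*\sF\otimes S),
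\]
where $\ola h,\ora h\colon\Hecke\to\Bun_G$ are the projections from the stack of modifications at $x$. We put $T_V=T_{S_V}$. These functors commute with colimits and preserve compact and ULA objects \cite[Theorem IX.2.2]{FS}. We orient modifications so that $T_ST_{S'}=T_{S\star S'}$.

The complex $S$ is ULA for both projections $h$. So \cite[Proposition IV.2.19]{FS} gives
\begin{equation}\label{eq:ULA}
 \bD S\otimes h^*\sF\simeq R\mathscr Hom(S,h^!\sF).
\end{equation}
It follows that $\bD T_S=T_{\bD S}\bD$, and that $T_{\sw^*\bD S}$ is right adjoint to $T_S$.

For a dominant cocharacter $\lambda$, let $j_\lambda\colon\Gr^\lambda\to\Gr$ be the Schubert cell. It has dimension $d_\lambda=\langle2\rho,\lambda\rangle$, and it is fibered over a flag variety $G/P_\lambda$. We put $n_\lambda=\dim G/P_\lambda$ and
\[
 N_\lambda=\bD(j_{\lambda!}\Lambda[d_\lambda])[n_\lambda]=Rj_{\lambda*}\Lambda[d_\lambda+n_\lambda]\in\cH .
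\]
The involution $\sw^*$ permutes the $N_\lambda$.

\section{Artin vanishing}\label{sec:Artin}
Our diamonds are locally spatial, separated, compactifiable and locally of finite transcendence dimension over $\Spd C$. We identify a rigid space over $C^\flat$ with its diamond.

A geometric point $z\colon\Spa(L,\cO_L)\to X$ has a smallest complete algebraically closed field of definition, as one sees on a quasi-pro-\'etale perfectoid cover. Let $r(z)$ be the transcendence degree over $k$ of the residue field of that field. Quasi-pro-\'etale maps preserve $r$.

A \emph{$p$-tower} over $Z_0$ is a cofiltered limit $Z=\varprojlim Z_i\to Z_0$ of finite \'etale maps whose degrees are powers of $p$. Let $Z_0$ be spatial, and $\sF$ a bounded complex on it. Then $H^n(Z,\sF)=\varinjlim H^n(Z_i,\sF)$ by \cite[Proposition 14.9]{Sch}. The transition maps are injective, since $\ell\ne p$. A quasi-compact separated \'etale $Z$-space descends to some $Z_i$. In particular, $p$-towers over spatial diamonds are stable under composition.

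A ULA complex $\sF$ is overconvergent, and $R\Gamma_c(W,\sF)$ is perfect for quasi-compact $W$. Moreover $\bD\sF$ is ULA and $\sF=\bD\bD\sF$ \cite[Definition IV.2.1, Corollary IV.2.25]{FS}. So $H^n(X,\sF)$ is dual to $H_c^{-n}(X,\bD\sF)$, and therefore
\begin{equation}\label{eq:lim}
 H^n(X,\sF)=\varprojlim_W H^n(W,\sF),
\end{equation}
where $W$ runs through the quasi-compact open subsets. Together with the injectivity above, this gives the following.

\begin{lem}\label{lem:exhaust}
Let $X_\infty\to X$ be a $p$-tower, and $\sF$ a bounded ULA complex on $X$. Assume that every quasi-compact subset of $X_\infty$ lies in a quasi-compact open subset $\Omega$ with $H^n(\Omega,\sF)=0$. Then $H^n(X,\sF)=0$.
\end{lem}

\begin{thm}\label{thm:Artin}
Let $U$ be an affinoid rigid space over $C^\flat$, and $i\colon Z\to U$ a closed immersion of diamonds. Assume that $Z$ is a $p$-tower over a spatial diamond $Z_0$. Let $\sF$ be a bounded ULA complex on $Z_0$ whose stalk at each geometric point $z$ lies in degrees $\le-r(z)$. Then $H^n(Z,\sF)=0$ for $n>0$.
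\end{thm}

We put $\sG=i_*(\sF|_Z)$. This is an overconvergent complex on $U$. Local acyclicity is used through the next lemma, which replaces Berkovich's description of nearby cycles by open tubes \cite{Ber}.

\begin{lem}\label{lem:tube}
Let $U'\to U$ be \'etale with $U'$ affinoid. Let $\fU$ be an affine formal model of $U'$ with specialization map $\spe$, and let $y\in\fU(k)$. Assume that $\alpha\in H^n(U',\sG)$ vanishes on every quasi-compact open subset contained in $\spe^{-1}(y)$. Then the germ of $\alpha$ in $(R^n\spe_*\sG)_y$ is zero.
\end{lem}
\begin{proof}
We have $(R\spe_*\sG)_y=R\Gamma(\spe^{-1}(y),\sG)$ (cf.\ \cite[\S3.5]{Hu}). Indeed, by proper base change it suffices to check the corresponding base change on the limit of all admissible blow-ups. There it says that a sheaf on $\Spa(L,L^+)$, for a field $L$, has the same cohomology as its restriction to the closed point.

Let $T$ be the preimage of $\spe^{-1}(y)$ in $Z'=Z\times_UU'$. We must show that $\alpha|_T=0$. The set $T$ is defined by $|t_j|<1$ for a system of topological generators $t_j$ of $\cO(\fU)$. So it has quasi-compact complement, and it is closed even in the canonical compactification of $Z'$. We descend $Z'$, $T$ and $\alpha$ to a finite level $Z_1$, $T_1$ and $\alpha_1$. These two properties still hold, and $\sF$ is ULA on $Z_1$.

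Put $W=Z_1\setminus T_1$ and $T_1^\circ=Z_1\setminus\ol W$. For complexes supported on $T_1$ we have $R\Gamma_c=R\Gamma$. Hence $R\Gamma(T_1,\sF)$ is the cone of $R\Gamma_c(W,\sF)\to R\Gamma_c(Z_1,\sF)$. It is perfect, and its dual is the fiber of
\[
 R\Gamma(Z_1,\bD\sF)\longrightarrow R\Gamma(W,\bD\sF)=R\Gamma(\ol W,\bD\sF).
\]
The equality holds by overconvergence. This fiber is $R\Gamma_c(T_1^\circ,\bD\sF)$. Dualizing again, we see that the restriction $R\Gamma(T_1,\sF)\to R\Gamma(T_1^\circ,\sF)$ is an isomorphism.

The preimage in $Z'$ of a quasi-compact open subset of $T_1^\circ$ lies in $\{|t_j|\le s\text{ for all }j\}$ for some $s<1$. By the assumption and injectivity in $p$-towers, $\alpha_1$ vanishes on each such subset. We conclude by \eqref{eq:lim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Artin}]
Let $U'$ be affinoid and \'etale over $U$, and let $g_1,\dots,g_e$ be power-bounded functions on $U'$. Let $\eta$ be a separable closure of the generic point of $\bA^e_k$. An affine \'etale neighborhood $B$ of $\eta$ lifts to an affinoid which is \'etale over the unit polydisc. Let $U'_B$ be its pullback under $(g_1,\dots,g_e)$, and put
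\[
 H^n_\eta(U')=\varinjlim_B H^n(U'_B,\sG).
\]
We show that $H^n_\eta(U')=0$ for $n>-e$, for all such data, by decreasing induction on $e$. The case $e=0$ is the theorem. If $e>\dim U$, then some $U'_B$ is empty. So we fix $e$ and $n>-e$, and assume the claim for larger $e$.

\emph{Step 1.} Let $\fU$ be an affine formal model of $U'$ on which the $g_j$ are regular. Let $\Psi$ be the restriction of $R\spe_*\sG$ to the affine $\eta$-scheme $\fU_\eta=\fU_k\times_{\bA^e}\eta$. Then $H^n_\eta(U')=H^n(\fU_\eta,\Psi)$. We claim that a class in this group is zero if all its germs are zero.

Let $\xi\in\fU_\eta$ be a point whose closure has dimension $j\ge1$. Its residue field has transcendence degree $e+j$ over $k$. Lift a transcendence basis to functions near $\xi$. The stalk $\Psi_\xi$ is then a colimit of groups covered by the induction hypothesis, so it lies in degrees $\le-e-j$. Artin's theorem \cite[XIV, 3.1]{SGA4} now gives $H^n(\fU_\eta,\tau^{\le-e}\Psi)=0$. The cohomology sheaves of $\tau^{>-e}\Psi$ have non-zero stalks only at closed points, so they have no higher cohomology. The claim follows.

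\emph{Step 2.} Let $t\in\cO(U')$. We claim that $\alpha\in H^n_\eta(U')$ is zero if its restrictions to $\{|t|\le1\}$ and $\{|t|\ge1\}$ are zero.

Assume that $\alpha\ne0$, and put $U_s=\{|t|\le s\}$. By overconvergence, $H^n_\eta(U_s)=\varinjlim_{s'>s}H^n_\eta(U_{s'})$. So there is a least $s$ with $\alpha|_{U_s}\ne0$, and $s>1$. Take $c\in C^\flat$ with $|c|=s$, and a model $\fU$ of $U_s$ on which $t/c$ and the $g_j$ are regular. By Step 1, $\alpha$ has a non-zero germ at some $\xi\in\fU_\eta$. The function $t/c$ vanishes at $\xi$, because $\alpha$ is zero on $\{|t|=s\}$.

Choose a connected $B$ such that $\alpha$ is defined on $U_{s,B}$, and let $\fU_B$ be the induced model of $U_{s,B}$. Take an increasing sequence $s_m\to s$. For each $m$, $\alpha$ vanishes on $U_{s_m,B_m}$ for some dominant \'etale $B_m\to B$. The closure of the image of $\xi$ in $\fU_{B,k}$ dominates $B$. Since $k$ is uncountable, this closure contains a closed point $y$ whose image in $B$ lifts to every $B_m$. The tube $\spe^{-1}(y)$ then lifts to every $U_{s,B_m}$. As $t/c$ vanishes at $y$, each quasi-compact open subset of the tube lies in some $\{|t|\le s_m\}$. So $\alpha$ vanishes on all these subsets. By Lemma \ref{lem:tube}, the germ of $\alpha$ at $y$ is zero. Then the germ at $\xi$ is zero too, a contradiction.

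\emph{Step 3.} Every open covering of an affinoid is refined by an iteration of the coverings in Step 2 \cite[8.2.2]{BGR}. So it suffices to show that $\alpha$ vanishes near each point of $U'$. The colimit of $H^n_\eta$ over the neighborhoods of a point is zero unless the point lies in $Z$ and specializes to the generic point of $\bA^e_k$. In that case, let $z$ be its rank one generalization. By overconvergence, the colimit is computed by the Galois cohomology, with coefficients in $\sG_z$, of algebraic extensions of the completed residue field at $z$ whose residue fields contain $k(\eta)$. These fields have divisible value group, so their $\ell$-cohomological dimension is at most $r(z)-e$. Since $\sG_z$ lies in degrees $\le-r(z)$, the colimit vanishes for $n>-e$.
\end{proof}

\section{Two estimates on the Hecke stack}\label{sec:charts}
A \emph{cell} of dimension $d$ is a diamond obtained from $\Spd C$ by $d$ successive torsors under groups $(\bA^1_{C'})^\diamond$, where the $C'$ are untilts of $C^\flat$ over $E$. Its points satisfy $r(z)\le d$.

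The preimage in $\Gr^\lambda$ of the open Bruhat cell of $G/P_\lambda$ is a product of spaces $\mathbb B_{\mathrm{dR}}^+/\mathrm{Fil}^{\langle a,\lambda\rangle}$, where $a$ runs through the positive roots. So it is a cell of dimension $d_\lambda$. Taking general translates, we see that $\Gr^\lambda$ is covered by $n_\lambda+1$ open cells.

\begin{lem}\label{lem:cell}
Each quasi-compact subset of a cell of dimension $d$ lies in a quasi-compact open subset $\Omega$ admitting a $p$-tower $U\to\Omega$, where $U$ is a smooth affinoid of dimension $d$ over $C^\flat$.
\end{lem}
\begin{proof}
A closed disc over $C'$ is isomorphic to $\{|T-1|\le|p|\}$. Extracting all $p$-power roots of $T$ gives a $p$-tower. By tilting, it is a rational subset of the unit circle over $C^\flat$.

Now let $A\to A'$ be one of the torsors, and let $U'\to\Omega'\subset A'$ be given by induction. The torsor is trivial over $U'$, because the diamond of $U'$ is affinoid perfectoid. The descent datum is a function on the quasi-compact space $U'\times_{\Omega'}U'$, so it is bounded. Hence $U'\times D$ descends to an open subset of $A$ for each large disc $D$. We apply the first case to $D$.
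\end{proof}

Put $Y_\mu=G_C^{\mathrm{an},\diamond}\times\Gr^\mu$ and $m=\dim G+d_\mu$. Modifying the trivial bundle gives a map $Y_\mu\to\Bun_G$. These maps are jointly surjective \cite[Proposition III.3.1]{FS}. An open pro-$p$ subgroup $K\subset G(E)$ acts diagonally and freely on $Y_\mu$. The map $Y_\mu/K\to\Bun_G$ is smooth of dimension $m$. Indeed, it is the composite of a map to $[\Gr^\mu/K]$ with fiber $G_C^{\mathrm{an},\diamond}$, an \'etale map to $\Hecke^\mu$, and a projection.

\begin{defn}
A \emph{chart} of dimension $m$ is an affinoid $U$ over $C^\flat$ which is a $p$-tower over a quasi-compact separated \'etale $Y_\mu$-space, and on which the universal bundle is trivial along the formal completion at $x$.
\end{defn}

Charts cover $Y_\mu$ by Lemma \ref{lem:cell}. An affinoid which is \'etale over a chart is a chart. A chart is a $p$-tower $U=\varprojlim U_i$, where each $U_i$ is spatial and \'etale over $Y_\mu/K$. We call the $U_i$ its \emph{finite levels}. They are smooth of dimension $m$ over $\Bun_G$.

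\begin{lem}\label{lem:rank}
Let $z$ be a geometric point of $Y_\mu\times_{\Bun_G}\Hecke^\lambda$ at which the last bundle is isomorphic to $\sE_b$. Then $r(z)\le m+d_\lambda-d_b$.
\end{lem}
\begin{proof}
The group $\wt J_b$ is a successive extension of $J_b(E)$ and of positive Banach--Colmez spaces of total degree $d_b$ \cite[Proposition III.5.1]{FS}. The space of sections of $\cO(d/h)$ is an extension of $\mathbb B_{\mathrm{dR}}^+/\mathrm{Fil}^d$ by $E^h$. So $\wt J_b$ is built from $d_b$ affine lines and some locally profinite groups. Let $\wt z$ consist of $z$ and an isomorphism of the last bundle with $\sE_b$. It follows that
\begin{equation}\label{eq:rank}
 r(\wt z)\le r(z)+d_b,
\end{equation}
with equality if we choose Gauss points in all the affine lines. Now read the modifications backwards, starting from $\sE_b$. The space of all $\wt z$ becomes a $G(E)$-torsor over an open subset of the product of $G_C^{\mathrm{an},\diamond}$ and a twisted product of two Schubert cells of dimensions $d_\lambda$ and $d_\mu$. Hence $r(\wt z)\le m+d_\lambda$.
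\end{proof}

\begin{prop}\label{prop:crit}
Let $\sG\in\cD$ be bounded on quasi-compact open substacks. Assume that $H^n(U,\sG)=0$ for every chart $U$ and every $n$ greater than its dimension. Then $\sG\in\pD^{\le0}$.
\end{prop}
\begin{proof}
Fix $b$. Choose $\mu$ such that the image of $Y_\mu$ meets $\Bun_G^b$. We use the space of all $\wt z$ from the previous proof, with $\lambda=0$. By Lemma \ref{lem:cell}, its quotient by $G(E)$ receives a quasi-pro-\'etale map from a non-empty smooth affinoid of dimension $m$. Let $L_1$ be the completed residue field at a Shilov point of this affinoid. The residue field of $L_1$ is finitely generated of transcendence degree $m$ over $k$.

Compact subgroups of $G(E)$ are virtually pro-$p$, and a fiber of a $p$-tower has a point of degree prime to $\ell$. So there is an algebraic extension $L_2/L_1$, whose degree has finite $\ell$-part, over whose completion our point lifts to a point $\wt z$ and then to a chart $U$. Let $z\in U$ be the image. It lies over $\Bun_G^b$, and $e=r(z)$ satisfies $e\ge m-d_b$ by \eqref{eq:rank}.

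Let $L$ be a finite separable extension of the completed residue field at $z$. We claim that $H^e(L,\Lambda)\ne0$. The inertia group of $L$ is pro-$p$, so we may replace $L$ by its residue field $k'$. Let $g_1,\dots,g_e$ be a transcendence basis of $k'$. By construction, $k'$ embeds in an algebraic extension of degree prime to $\ell$ of a finitely generated field $k_0$ containing the $g_j$. For general $a_j\in k$, the symbol $(g_1-a_1,\dots,g_e-a_e)$ is non-zero in $H^e(k_0,\Lambda)$. To see this, specialize to a subvariety of a smooth model of $k_0$ which is generically finite over $\bA^e$, and take iterated residues. So the symbol is non-zero over $k'$, as claimed.

Assume that $H^n(i_b^*\sG)\ne0$. The Galois group at $z$ acts on the stalk of $\sG$ through a continuous map to $J_b(E)$. Choose $L$ such that the image of its Galois group is pro-$p$ and fixes a non-zero vector of $H^n(i_b^*\sG)$. Then $\Lambda[-n]$ is a direct summand of $\sG|_{\Spa L}$. Hence $H^{n+e}(L,\sG)\ne0$. This group is a colimit of groups $H^{n+e}(U',\sG)$ for affinoids $U'$ \'etale over $U$. So $n+e\le m$, and $n\le d_b$.
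\end{proof}

\begin{prop}\label{prop:upper}
The functor $T_{N_\lambda}$ preserves $\pD^{\le0}$.
\end{prop}
\begin{proof}
First let $\sF\in\pD^{\le0}$ be bounded and ULA. Let $U=\varprojlim U_i$ be a chart of dimension $m$. Put $X_i=U_i\times_{\Bun_G}\Hecke^\lambda$. By \eqref{eq:ULA} and smooth base change,
\[
 R\Gamma(U_i,T_{N_\lambda}\sF)=R\Gamma(X_i,\ola h^*\sF)[d_\lambda+n_\lambda].
\]
The map $\ola h\colon X_i\to\Bun_G$ is smooth, so $\ola h^*\sF$ is ULA. By Lemma \ref{lem:rank}, its stalk at $z$ lies in degrees $\le m+d_\lambda-r(z)$.

We have $\varprojlim X_i\simeq U\times\Gr^\lambda$. A quasi-compact subset of $\Gr^\lambda$ lies in a union $\Omega=\Omega_0\cup\dots\cup\Omega_{n_\lambda}$, where each $\Omega_a$ has a $p$-tower $W_a\to\Omega_a$ as in Lemma \ref{lem:cell}. For a non-empty set $A$ of indices, $\Omega_A=\bigcap_{a\in A}\Omega_a$ is closed in $\prod_{a\in A}\Omega_a$. So $U\times\Omega_A$ has a $p$-tower which is closed in the affinoid $U\times\prod_{a\in A}W_a$. Also, $U\times\Omega_A$ is a $p$-tower over an open subset of some $X_i$. Theorem \ref{thm:Artin} gives
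\[
 H^n(U\times\Omega_A,\ola h^*\sF)=0\quad\text{for }n>m+d_\lambda.
\]
The \v Cech spectral sequence gives the vanishing on $U\times\Omega$ for $n>m+d_\lambda+n_\lambda$. By Lemma \ref{lem:exhaust}, the same holds on each $X_i$. Proposition \ref{prop:crit} now shows that $T_{N_\lambda}\sF\in\pD^{\le0}$.

For the general case it suffices to treat a generator $P=P_{b',K}$. Let $\sigma$ be an irreducible representation of $J_b(E)$. Since $\sigma$ is admissible, we have $i_{b*}\sigma[-d_b]=\bD\sF$, where $\sF=i_{b!}\sigma'[-d_b]$ and $\sigma'$ is a twist of the contragredient of $\sigma$. By the first case and Lemma \ref{lem:dual},
\[
 \Hom(T_{N_\lambda}P,\bD\sF[-n])=\Hom(P,(\bD T_{\sw^*N_\lambda}\sF)[-n])=0\quad\text{for }n>0 .
\]
The complex $i_b^*T_{N_\lambda}P$ is compact. So its top cohomology is finitely generated, and has an irreducible quotient. Hence it lies in degree $\le d_b$.
\end{proof}

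\begin{prop}\label{prop:lower}
Let $f\colon U_0\to\Bun_G$ be a finite level of a chart $U$ of dimension $m$, and put $Q=f_!\Lambda[m]$. Such objects are compact generators of $\cD$, and $T_VQ\in\pD^{\ge0}$ for all $V$.
\end{prop}
\begin{proof}
We have $R\Hom(Q,\sF)=R\Gamma(U_0,f^!\sF)[-m]$. This commutes with direct sums, since $U_0$ is spatial of finite cohomological dimension. If it vanishes for all $U_0$, then all stalks of $\sF$ vanish. This proves the first claim.

Let $U'_0$ be a finite level of a chart $U'$ of dimension $m'$. Let $\Hecke_V$ be the support of $S_V$, and put
\[
 X=U_0'\times_{\Bun_G}\Hecke_V\times_{\Bun_G}U_0 .
\]
By base change and duality, $R\Gamma(U'_0,\bD T_VQ)[m']=R\Gamma(X,\mathscr K)$, where $\mathscr K$ is the pullback of $(\bD S_V)[m+m']$, up to a local system of rank one. By Lemma \ref{lem:dual} and Proposition \ref{prop:crit}, it suffices to show that $H^n(X,\mathscr K)=0$ for $n>0$.

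The complex $\mathscr K$ is ULA, because $X$ is smooth over $\Hecke_V$. Let $z$ be a point of $X$ over $\Hecke^\nu$. The stalk $\mathscr K_z$ lies in degrees $\le-m-m'-d_\nu$. Up to pro-\'etale data, $z$ consists of two points of $G_C^{\mathrm{an}}$ and three successive modifications of the trivial bundle. So $r(z)\le m+m'+d_\nu$. Thus $\mathscr K$ satisfies the condition in Theorem \ref{thm:Artin}.

Consider the $p$-tower $X_\infty=U'\times_{\Bun_G}\Hecke_V\times_{\Bun_G}U$ over $X$. Over a point of $U'\times U$, a point of $X_\infty$ is determined by the composite of the three modifications. This is an automorphism $g$ of the trivial bundle away from $x$. Fix an embedding $G\subset\mathrm{SL}_N$. The entries of $g$ are sections of $\cO(cx)$ for a fixed $c$. The conditions that a matrix of such sections lies in $G$ and gives a point of $\Hecke_V$ are closed.

Choose further distinct points $x_0,\dots,x_c$ of the curve, and evaluate sections there. This identifies $H^0(\cO(cx))$ with the kernel of a map from a product of affine lines to $H^1(\cO(cx-\sum x_j))$. The last space is separated \cite[Proposition II.3.5]{FS}. Hence we obtain a closed immersion $X_\infty\to U'\times U\times A$, where $A$ is a cell. For $\Omega\subset A$ as in Lemma \ref{lem:cell}, Theorem \ref{thm:Artin} shows that $\mathscr K$ has no cohomology in positive degrees on the preimage of $\Omega$ in $X_\infty$. We conclude by Lemma \ref{lem:exhaust}.
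\end{proof}

\section{The local Hecke stack}\label{sec:local}
The aim of this section is the following result.

\begin{prop}\label{prop:local}
Let $V\in\Rep(\wh G)$. There is a triangle $S\to S_{\mathbf 1}\to S'$ in $\cH$ such that $S'$ lies in perverse degrees $\le-1$, and $S\star S_V$ is a successive extension of objects $N_\lambda[n]$ with $n\ge0$.
\end{prop}

The group $G_C$ is split. By \cite[Corollary VI.6.7]{FS}, specialization over $\Spd\cO_C$ identifies $\cH$ with the bounded $L^+G$-equivariant derived category of the Witt vector affine Grassmannian over $k$. This is compatible with convolution, duality, perversity and the objects $j_{\lambda!}\Lambda$. So we work in this section with the perfect ind-schemes $\Gr$ and $\Fl$ of \cite{Zhu} and \cite{BS}. We may assume that $G$ is adjoint, since $S$ will be supported on the neutral component and each component of $\Gr$ is a component for the adjoint group.

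Let $I$ be the Iwahori subgroup, $I_u$ its pro-unipotent radical, and $W$ the finite Weyl group. We write $\Delta_y$ and $\nabla_y$ for the standard and costandard perverse sheaves of an $I$-orbit $y$ in $\Gr$ or $\Fl$, and $\Lambda_y$ for the extension by zero of the constant sheaf. The $I$-orbits in $\Gr$ are those of the points $\varpi^y$, for cocharacters $y$. Let $y_\lambda$ be the smallest $I$-orbit in $\Gr^\lambda$. It has dimension $d_\lambda-n_\lambda$. Convolution on the left with $\Delta_w$ is left t-exact, and its inverse is convolution with $\nabla_{w^{-1}}$.

Let $\Xi$ be the indecomposable tilting perverse sheaf with full support on $G/B\subset\Fl$. It is self-dual, it contains each $\Delta_w$ with $w\in W$ once, and it is the projective cover of the skyscraper sheaf \cite[\S6]{AR}. By the last property, its direct image on $G/P$ vanishes for each parabolic $P\supsetneq B$. Put
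\[
 \Theta=\Xi\star^I(-),
\]
a functor from $I$-equivariant to $I_u$-equivariant complexes. It is t-exact, since $\Xi$ is tilting. It kills the complexes which are equivariant under the minimal parahoric subgroup attached to a simple reflection in $W$. Hence $\Theta(\Delta_w\star-)\simeq\Theta\simeq\Theta(\nabla_w\star-)$ for $w\in W$. So for $y\subset\Gr^\lambda$ we have $\Theta\Delta_y\simeq\Theta\Delta_{y_\lambda}$. This is zero if $\lambda$ is singular. If $\lambda$ is regular, it is filtered by the $\Delta_{y'}$ with $y'\in W\lambda$, each occurring once.

Let $\check\rho$ be the half-sum of the positive coroots.

\begin{lem}\label{lem:St}
For each $a\ge1$, there are $y,y'\in W\ell^a\check\rho$ and a non-zero map $\nabla_y\to\Delta_{y'}$.
\end{lem}
\begin{proof}
Put $X=\Theta\Delta_{y_{\check\rho}}$. All dominant $\lambda<\check\rho$ are singular, so $X\simeq\Theta\nabla_{y_{\check\rho}}$ is self-dual. We may compute $X$ from the open $I$-orbit in $\Gr^{\check\rho}$. The semismallness of spherical convolution then shows that $X\star-$ is right t-exact on $\cH$. By duality it is t-exact.

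Call a complex on $\Fl$ \emph{even} if it is a successive extension of objects $\Theta\Lambda_w[2n]$ with $w$ minimal in $Ww$. Even complexes are stable under right convolution with the constant sheaf on the projective line attached to a simple affine reflection $s$. Indeed, up to an even shift, this sends $\Lambda_w$ to the constant sheaf on the union of the orbits $w$ and $ws$. Either $ws$ is minimal in $Wws$, or $ws=s'w$ for a simple $s'\in W$. In the second case $\Theta$ kills the sheaf. Even complexes are also stable under right translation by elements of length zero. The pullback of $\Theta\Lambda_{y_{\check\rho}}$ to $\Fl$ is even. The direct image on $\Gr$ of an even complex is a successive extension of objects $\Theta\Lambda_{y_\lambda}[2n]$ with $\lambda$ regular.

Put $\nu=(\ell^a-1)\check\rho$. Let $R$ be a Demazure resolution of the closure of $y_\nu$. Let $M\in\cH$ be the direct image of $\Lambda[d_\nu]$ under the resolution $L^+G\times^IR\to\Gr^{\le\nu}$. The parity of $d_\lambda$ is constant on each component of $\Gr$. So the previous paragraph shows that $X\star M$ is a successive extension of even shifts of the perverse sheaves $\Theta\Delta_{y_\lambda}$. Hence
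\[
 \pH^0(X\star M)=X\star\pH^0(M)
\]
has a standard filtration. It is self-dual, so it is tilting.

The representation corresponding to $\pH^0(M)$ has highest weight $\nu$. The Steinberg module $\mathrm{St}$ of highest weight $\nu$ is both a Weyl module and a dual Weyl module \cite[II.3.18--19]{Ja}. So it is a direct summand of this representation. Hence $T=X\star S_{\mathrm{St}}$ is a self-dual tilting sheaf.

For a complex $Y$ on $\Gr$, put $\chi(Y)=\sum_y\chi(Y_{\varpi^y})e^y$. Localization to the fixed points of the maximal torus gives $\chi(X\star S_{\mathrm{St}})=\chi(X)\chi(S_{\mathrm{St}})$ and $\chi(S_{\mathrm{St}})=\pm\operatorname{ch}\mathrm{St}$. By Weyl's character formula,
\[
 \chi(T)=\pm\Bigl(\sum_{w\in W}\operatorname{sgn}(w)e^{w\check\rho}\Bigr)\operatorname{ch}\mathrm{St}
 =\pm\sum_{w\in W}\operatorname{sgn}(w)e^{w\ell^a\check\rho}.
\]
So $T\neq0$, and its standard and costandard filtrations involve only orbits in $W\ell^a\check\rho$. The claim follows from $\Hom(T,T)\ne0$.
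\end{proof}

\begin{lem}\label{lem:Pieri}
Fix $V$. If $y$ is far enough from all root hyperplanes, then $\nabla_y\star S_V$ has a costandard filtration.
\end{lem}
\begin{proof}
We prove the dual statement. The stalk of $\Lambda_y\star S_V$ at $\varpi^z$ is
\[
 R\Gamma_c(\varpi^{-z}I\varpi^z\cdot\varpi^{y-z},\ \sw^*S_V).
\]
It vanishes unless $y-z$ lies in a finite set depending only on $V$, because the retraction of the building onto an apartment does not increase distances. So $y$ and $z$ lie deep in the same chamber. Let $N$ be the unipotent group of the roots which are positive on this chamber, and $2\rho_N$ the sum of these roots. In the Iwahori decomposition of $\varpi^{-z}I\varpi^z$, the factor in the loop group of $N$ is very large, and the opposite factor lies in a deep congruence subgroup. So, on the support of $\sw^*S_V$, the orbit above coincides with the semi-infinite orbit of $\varpi^{y-z}$ for $N$. By \cite[Proposition VI.7.4]{FS}, the stalk lies in the single degree $\langle2\rho_N,y-z\rangle$. This is the difference of the dimensions of the $I$-orbits $y$ and $z$. Hence $\Delta_y\star S_V$ has a standard filtration.
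\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $\nabla_y\to\Delta_{y'}$ as in Lemma \ref{lem:St}, with $a$ so large that Lemma \ref{lem:Pieri} applies to $y$. It is a map of perverse sheaves, so it is $I$-equivariant. Write $\Delta_{y'}=\Delta_w\star^IS_{\mathbf 1}$. We obtain a non-zero map $\nabla_{w^{-1}}\star^I\nabla_y\to S_{\mathbf 1}$.

Let $\Av$ be left adjoint to the forgetful functor from $L^+G$-equivariant to $I$-equivariant complexes. It is the direct image along a $G/B$-fibration, shifted by $2\dim G/B$, and it is right t-exact. Put
\[
 S=\Av(\nabla_{w^{-1}}\star^I\nabla_y).
\]
Then $S$ lies in perverse degrees $\le0$ and has a non-zero map to the simple object $S_{\mathbf 1}$. So the cone $S'$ lies in perverse degrees $\le-1$.

We have $S\star S_V=\Av(\nabla_{w^{-1}}\star^I\nabla_y\star S_V)$. For a simple reflection $s$, the complex $\nabla_s\star^I\nabla_z$ is a successive extension of objects among $\nabla_{sz}$, $\nabla_z$ and $\nabla_z[1]$. By Lemma \ref{lem:Pieri}, $S\star S_V$ is therefore a successive extension of objects $\Av(\nabla_z)[n]$ with $n\ge0$.

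Let $z\subset\Gr^\lambda$. Then $\Av(\nabla_z)=Rj_{\lambda*}L$, where $L$ has constant cohomology sheaves. Its stalk is $R\Gamma(O,\Lambda)[\dim z+2\dim G/B]$ for a $P_\lambda$-orbit $O$ in $G/B$. Such an orbit is an affine space bundle over the flag variety of the Levi quotient of $P_\lambda$. This flag variety has dimension $\dim G/B-n_\lambda$. So $L$ lies in degrees at most
\[
 -2n_\lambda-\dim z\le-d_\lambda-n_\lambda.
\]
Hence $\Av(\nabla_z)$ is a successive extension of objects $N_\lambda[n]$ with $n\ge0$.
\end{proof}

By Propositions \ref{prop:upper} and \ref{prop:local}, we obtain the following.

\begin{cor}\label{cor:key}
For each $V$, there is a triangle of functors $T_S\to\mathrm{id}\to T_{S'}$ such that $T_ST_V$ preserves $\pD^{\le0}$, and $T_{S'}$ is a successive extension of functors $T_{V'}[n]$ with $n\ge1$.
\end{cor}

\section{The Hecke t-structure}\label{sec:main}
Let $\hD^{\le0}$ be the subcategory generated under colimits and extensions by the compact objects $T_VP_{b,K}$. This defines a t-structure whose cohomology functors commute with filtered colimits. Since $T_V$ and $T_{V^*}$ are adjoint on both sides, $\hD^{\ge0}$ is as in the introduction, and all $T_V$ are t-exact. We have
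\[
 \pD^{\le0}\subset\hD^{\le0},\qquad\hD^{\ge0}\subset\pD^{\ge0}.
\]
In particular $\bigcap_n\hD^{\ge n}=0$. So the anti-tempered objects are exactly those of $\bigcap_n\hD^{\le-n}$.

\begin{prop}\label{prop:neg}
If $\sF\in\pD^{\ge0}$, then $\hH^n(\sF)=0$ for $n<0$.
\end{prop}
\begin{proof}
Put $X={}^h\tau^{\le-1}\sF$. Assume that $X\in\hD^{\le-m}$ for some $m\ge1$. By induction, it suffices to show that $\hH^{-m}(X)=0$. The object $X$ is a filtered colimit of objects $Y$ which are finite successive extensions of objects $T_{V_j}P_{b_j,K_j}[n_j]$ with $n_j\ge m$. So it suffices to show that any map $Y\to X$ from such an object is zero on $\hH^{-m}$.

Apply Corollary \ref{cor:key} to $V=\bigoplus_jV_j$. Then $T_{S'}Y\in\hD^{\le-m-1}$, so $T_SY\to Y$ is surjective on $\hH^{-m}$. On the other hand, $T_SY\in\pD^{\le-1}\subset\hD^{\le-1}$. Hence
\[
 \Hom(T_SY,X)=\Hom(T_SY,\sF)=0 .
\]
So the composite $T_SY\to Y\to X$ is zero, and the claim follows.
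\end{proof}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Every compact object $\sF$ is bounded for the Hecke t-structure, and $\Hom(X,\sF)=0$ for anti-tempered $X$. In particular, the quotient functor by the anti-tempered objects is fully faithful on compact objects.
\item We have $\hH^n(\sF)\simeq\hH^0(\pH^n(\sF))$ for all $\sF\in\cD$. The functor $\hH^0$ is exact on perverse sheaves. It identifies the heart of the Hecke t-structure with their Serre quotient by the anti-tempered perverse sheaves.
\item If $\sF\in\pD^{\le0}$ (resp.\ $\pD^{\ge0}$), then $\pH^n(T_V\sF)$ is anti-tempered for $n>0$ (resp.\ $n<0$).
\item If $\sF\in\pD^{\ge0}$ is compact, then $T_V\sF\in\pD^{\ge0}$. If $\sF$ is perverse and both $\sF$ and $\bD\sF$ are compact, then $T_V\sF$ is perverse.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The compact generators $P_{b,K}$ lie in $\hD^{\le0}$. The compact generators of Proposition \ref{prop:lower} lie in $\hD^{\ge0}$. Each family generates the compact objects as a thick subcategory, so compact objects are bounded. The rest follows, since an anti-tempered object lies in all $\hD^{\le-n}$.

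(2) The object ${}^p\tau^{<n}\sF$ has no Hecke cohomology in degrees $\ge n$. By Proposition \ref{prop:neg}, ${}^p\tau^{>n}\sF$ has none in degrees $\le n$. This gives the formula, and the exactness of $\hH^0$. On the hearts, $\pH^0$ is right adjoint to $\hH^0$. The counit $\hH^0\pH^0\to\mathrm{id}$ is an isomorphism by the formula. An exact functor with a fully faithful right adjoint is the Serre quotient by its kernel.

(3) By (2), we have $\hH^0(\pH^n(T_V\sF))=\hH^n(T_V\sF)=T_V\,\hH^0(\pH^n\sF)=0$.

(4) By (1) and Proposition \ref{prop:neg}, $\sF$ lies in $\hD^{\ge0}$. This is the first claim. For the second, apply the first to $\sF$ and $\bD\sF$, and use Lemma \ref{lem:dual}.
\end{proof}

For example, (3) shows that the constant sheaf is anti-tempered if $G$ is not a torus. By (1), no non-zero compact object is anti-tempered.

\section{Local shtukas and the non-semi-stable locus}\label{sec:app}
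Let $b$ be basic and $b'$ arbitrary. Let $\cM^{\le\mu}_{b,b'}$ be the moduli space of modifications at $x$ between $\sE_b$ and $\sE_{b'}$ bounded by $\mu$, as in \cite[\S4]{GI}. Assume that the support of $S_V$ is bounded by $\mu$. By base change (cf.\ \cite[IX.3]{FS}),
\begin{equation}\label{eq:sht}
 i_b^*T_VP_{b',K}\simeq R\Gamma_c(\cM^{\le\mu}_{b,b'}/K,S_V)[d_{b'}]
\end{equation}
as complexes of representations of $J_b(E)$. Here we use that the compactly supported cohomology of the identity component of $\wt J_{b'}$ is $\Lambda[-2d_{b'}]$. The \emph{expected degree} is the degree $0$ in \eqref{eq:sht}. For minuscule $\mu$, it is the degree $d_\mu+d_{b'}$ in the cohomology with constant coefficients.

For an irreducible smooth representation $\pi$ of $J_b(E)$, let $\IC(\pi)$ be its intermediate extension from the open stratum $\Bun_G^b$. This is a simple perverse sheaf. We call $\pi$ \emph{Hecke tempered} if $\IC(\pi)$ is not anti-tempered.

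\begin{thm}\label{thm:dich}
\begin{enumerate}
\item Assume that $\pi$ is Hecke tempered. Then $\pi$ is not a subquotient of $H^n(i_b^*T_V\sF)$ for any perverse $\sF$ and any $n\ne0$. It is not a subquotient of $H^n(i_b^*T_VP_{b',K})$ for any $n>0$.
\item Assume that $\pi$ is not Hecke tempered. Then for each $N$ there are $b'$, $K$, $V$ and $n\ge N$ such that $\pi$ is a subquotient of $H^n(i_b^*T_VP_{b',K})$.
\end{enumerate}
\end{thm}
\begin{proof}
For $X\in\cD$, the representation $\pi$ is a subquotient of $H^n(i_b^*X)$ if and only if $\IC(\pi)$ is a subquotient of $\pH^n(X)$. So (1) follows from Theorem \ref{thm:main} (2) and (3).

Consider the objects $X$ such that $\pi$ is not a subquotient of $H^n(i_b^*X)$ for any $n\ge0$. They are stable under colimits and extensions. If (2) fails for $N$, they include all $T_VP_{b',K}[N]$, hence all of $\hD^{\le-N}$. This is impossible, since $\IC(\pi)\in\hD^{\le-N}$.
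\end{proof}

Now assume that $G$ is semisimple, and that $\ell$ does not divide the pro-order of $J_{b}(E)$ for any basic $b$. Then cuspidal irreducible representations of these groups are projective. Their categories of smooth representations have finite global dimension, by the action on the building. The decomposition by depth writes each of these categories as a product of categories with a finitely generated projective generator (cf.\ \cite[II.3, II.5]{Vi}).

\begin{thm}\label{thm:cusp}
Let $\pi$ be a cuspidal irreducible representation of $J_b(E)$, and write $\pi$ also for $i_{b!}\pi$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $T_V\pi$ vanishes on the non-semi-stable locus for all $V$.
\item[(b)] $\Hom(\pi,T_V\pi[n])=0$ for all $V$ and all $n\ne0$.
\item[(c)] $\pi$ is Hecke tempered.
\end{enumerate}
If they hold, the stalks of $T_V\pi$ are admissible projective representations in degree $0$.
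\end{thm}
\begin{proof}
The sheaf $\pi$ is compact and ULA, and $\Hom(\pi,X)=\Hom(\pi,H^0(i_b^*X))$ for all $X\in\cD$.

Assume (c), and put $X=T_V\pi$. By adjunction and Theorem \ref{thm:dich}, $\Hom(X,\sF[n])=0$ for all perverse $\sF$ and all $n\ne0$. The support of $X$ is finite. Let $b'$ be a point of it with no other specialization in it. For any smooth representation $\sigma$ of $J_{b'}(E)$, take $\sF=\pH^0(i_{b'!}\sigma[-d_{b'}])$. By the choice of $b'$, we obtain
\[
 \Hom(i_{b'}^*X[d_{b'}],\sigma[n])=\Hom(X,\sF[n])=0\quad\text{for }n\ne0.
\]
So $i_{b'}^*X[d_{b'}]$ is a projective representation in degree $0$. It is admissible, since $X$ is ULA. If $b'$ is not basic, the center of $J_{b'}(E)$ contains a discrete subgroup isomorphic to $\mathbb Z$. An admissible representation is a torsion $\Lambda[\mathbb Z]$-module, and a projective one is torsion-free. So $b'$ is basic. Since basic points have no proper generalizations, this proves (a), (b) and the last claim.

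Conversely, assume (a) or (b). We show that $\Hom(\pi,T_V\sF)=0$ for all $V$ and all $\sF\in\pD^{\le-1}$. As $\pi$ is compact, this implies $\Hom(\pi,\hD^{\le-1})=0$. Then (c) follows from $\Hom(\pi,\IC(\pi))\ne0$.

It suffices to find an exact functor $R$ with a map $R\to\mathrm{id}$ such that $RT_V$ preserves $\pD^{\le0}$ and $R\pi\to\pi$ has a section. Indeed, any map $\pi\to T_V\sF$ then factors through $RT_V\sF\in\pD^{\le-1}$, so it is zero.

If (b) holds, take $R=T_S$ from Corollary \ref{cor:key}. The section exists because $\Hom(\pi,T_{S'}\pi)=0$.

If (a) holds, we define $A_j\in\cH$ inductively. Put $A_0=S_{\mathbf 1}$. Given $A_j$, apply Corollary \ref{cor:key} to the sum of the perverse cohomology sheaves of $A_j\star S_V$, and put $A_{j+1}=S'\star A_j$. Then $A_j$ lies in perverse degrees $\le-j$. Let $R_j$ be the fiber of $\mathrm{id}\to T_{A_j}$. By construction, $R_jT_V$ preserves $\pD^{\le0}$. The object
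\[
 X=\varinjlim_jT_{A_j}\pi
\]
is anti-tempered. By (a), it is supported on the semi-stable locus.

Assume that $X\neq0$. Then there is a non-zero map $X\to i_{b'!}\sigma[n]$, where $b'$ is basic and $\sigma$ is an injective representation of bounded depth. The representation $\sigma$ has a finite resolution by direct summands of sums of one finitely generated projective representation. So $i_{b'!}\sigma$ is bounded below for the Hecke t-structure, by Theorem \ref{thm:main} (1). It therefore receives no non-zero map from a shift of $X$, a contradiction. Hence $X=0$. By compactness, $\pi\to T_{A_j}\pi$ is zero for some $j$, and we take $R=R_j$.
\end{proof}

\end{document}
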